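\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\def\RR{\mathbb{R}}
\def\Sph{\mathbb{S}}
\def\HH{\mathcal{H}}
\def\cR{\mathcal{R}}

\begin{document}

\title{Stationary Sets for Radial Log-Convex Densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all volume-constrained critical points of weighted perimeter, among sets of finite perimeter, for an arbitrary radial log-convex density on Euclidean space, hyperbolic space or an open hemisphere. They are the balls about the origin, and the finite unions of disjoint congruent balls in the region around the origin where the density is constant. Neither the set nor the density is assumed smooth. This strengthens Chambers' log-convex density theorem, which describes the global minimizers for smooth densities on $\RR^n$.
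\end{abstract}
\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $M$ be Euclidean space, hyperbolic space or an open hemisphere, of dimension $n\ge2$. Fix an origin $o$, which in the hemisphere is the pole. Let $r$ be the distance from $o$, and call the sets $B_t=\{r<t\}$ \emph{centered balls}. A \emph{radial log-convex density} is a function $f=e^{g(r)}$ with $g$ real-valued, convex and nondecreasing. It gives a weighted perimeter and volume
$$\Per(E)=\int_{\partial^*E}f\,d\HH^{n-1}\qquad\text{and}\qquad\Vol(E)=\int_Ef\,d\HH^n,$$
where $\partial^*E$ is the reduced boundary (see \cite{maggi}). We identify sets that differ by a null set. The sets we compare are always assumed to have positive finite Riemannian volume, finite weighted perimeter and volume, and, in the hemisphere, compact closure in $M$.

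Rosales, Ca\~nete, Bayle and Morgan \cite{rcbm} showed that the centered balls are stable for a smooth radial density on $\RR^n$ exactly when the density is log-convex. Brakke conjectured that they are then isoperimetric. Chambers \cite{chambers} proved this and determined all the minimizers. McGillivray \cite{mcg} removed the smoothness assumption in the plane, and Silini \cite{silini} treated smooth strictly log-convex densities on hyperbolic space.

We show that minimality is not needed for the conclusion: the first variation already forces it. For a smooth compactly supported vector field $X$ with flow $\Phi_t$, let $\delta\Per(X)$ and $\delta\Vol(X)$ be the right derivatives of $\Per(\Phi_tE)$ and $\Vol(\Phi_tE)$ at $t=0$. We call $E$ \emph{stationary} if
$$\delta\Per(X)\ge0\qquad\text{whenever}\qquad\delta\Vol(X)=0.$$
If $g$ is differentiable, then $\delta\Per$ is linear, and this says that $E$ has constant weighted mean curvature in the sense of distributions. Put
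$$\cR=\sup\{t:g(t)=g(0)\}.$$

\begin{thm}[Classification of Stationary Sets]\label{thm:main}
Let $f$ be any radial log-convex density on $M$. A set is stationary if and only if it is a centered ball or a finite union of disjoint congruent open geodesic balls contained in $B_\cR$. In particular, if $f$ has a strict minimum at $o$, then the centered balls are the only stationary sets.
\end{thm}

Call $E$ a \emph{local minimizer} if $\Per(E)\le\Per(F)$ whenever $\Vol(F)=\Vol(E)$ and $\Vol(E\triangle F)$ is small enough.

\begin{thm}[Local Minimizers are Isoperimetric Balls]\label{thm:iso}
For any radial log-convex density on $M$, centered balls minimize weighted perimeter among sets of the same weighted volume. Every local minimizer is a centered ball or a single ball contained in $B_\cR$, and so is a global minimizer.
\end{thm}

The proof also allows perimeter and volume to be weighted differently.

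\begin{thm}[Two Densities]\label{thm:two}
Keep $\Per$ as above, and redefine $\Vol(E)=\int_Ef\chi$, where $\chi$ is a positive, continuous, nonincreasing function of $r$.
\begin{enumerate}
\item Every stationary set is a centered ball or a finite union of disjoint balls in $B_\cR$, on the boundary of each of which $\chi$ is constant.
\item If $B$ is the centered ball with $\Vol(B)=\Vol(E)$, then $\Per(E)\ge\Per(B)$. Equality holds if and only if $E=B$, or $E$ is a ball in $B_\cR$ congruent to $B$.
\end{enumerate}
\end{thm}

The generalized log-convex density conjecture, as stated in \cite{dhkpz} following Morgan, predicts that for two smooth radial densities on $\RR^n$, centered balls are isoperimetric as soon as they are stable. This is false (Lemma \ref{lem:example}), so the monotonicity of $\chi$ cannot simply be replaced by stability. Nor can the hemisphere in Theorem \ref{thm:main} be replaced by the whole sphere, as the Clifford torus shows.

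Our argument is a variant of Alexandrov reflection \cite{alexandrov}. A hyperplane that misses $o$ is not a symmetry of the density, so at an ordinary first contact the two mean curvatures cannot be compared. We therefore move the hyperplanes toward $o$ from all directions at once. At the very first contact there is an extra first order condition, coming from rotations about $o$: the two normal geodesics pass at the same distance from $o$. Together with the monotonicity of $g'$, this orders the mean curvatures correctly. The other difficulty is that the hyperplanes might be stopped by a singular point of the boundary. We rule this out with an integral inequality for the chords of $E$.

The closest earlier results on critical points are the following. Johne and Silini \cite{js} and Bai and Xia \cite{bx1} proved Alexandrov theorems for smooth closed embedded hypersurfaces with radial density, the principal example being $e^{|x|^2/4}$ on $\RR^n$; see also \cite{bx3}. That work extends to warped products, which we do not consider. For the density $e^{|x|^2/4}$, Bai and Xia \cite{bx2} also classified local minimizers. For constant density, Theorem \ref{thm:main} is due to Delgadino and Maggi \cite{dm} in $\RR^n$ and to Maggi and Santilli \cite{ms} in hyperbolic space, by way of Heintze--Karcher inequalities. Haslhofer, Hershkovits and White \cite{hhw} developed moving planes for varifolds under a restriction on tangent cones, which we do not impose. The isoperimetric problem for two power densities, which lies outside our hypotheses, was recently treated up to the stability threshold by Fan, Li and Zhang \cite{flz}.

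Several of our tools have a history. Reflection in all hyperplanes that miss a fixed ball was used for geometric flows by Chow and Gulliver \cite{cg} and by Feldman and Kim \cite{fk}. Doubling of variables and inf-convolution come from the theory of viscosity solutions \cite{cil}. The chord inequality is an infinitesimal relative of Brock's continuous Steiner symmetrization \cite{brock}. Comparing the density term at two boundary points is also the core of Chambers' analysis of the generating curve.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Structure of Proof}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We work with two densities throughout. It is convenient to allow the continuous nonincreasing function $\chi\ge0$ to vanish for large $r$. Put $m=n-1$ and $a^\pm=\max(\pm a,0)$. Let $S(r)$ be $r$, $\sinh r$ or $\sin r$ according to the geometry, so that $S'>0$ on $M$. \emph{Bounded} means relatively compact in $M$, and a \emph{hyperplane} is a complete totally geodesic hypersurface. For the hemisphere, hyperplanes and reflections are taken in the full sphere.

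In the \emph{conformal model}, $M$ is $\RR^n$ or a Euclidean ball about $o=0$, with metric $\rho(|x|)^2|dx|^2$. Bounded geodesic balls are then the Euclidean balls with compact closure in $M$. Hyperplanes lie in Euclidean spheres or planes, and the reflections in them are the corresponding inversions.

Write $\nu$ for the outer unit normal of $E$, and set
$$c=\langle\nu,\nabla r\rangle.$$
Mean curvatures are unaveraged and are positive on small balls. We call a bounded set $E$ of finite perimeter and positive measure a \emph{solution} if there are a constant $\Lambda$ and a Borel function $\gamma$ on $\partial^*E$, with $g'_-(r)\le\gamma\le g'_+(r)$, such that
\begin{equation}\label{eq:EL}
\int_{\partial^*E}\dv_{\partial^*E}X=\int_{\partial^*E}H\langle X,\nu\rangle,\qquad H=\Lambda\chi-\gamma c,
\end{equation}
for all smooth $X$. Every stationary set is a solution (Lemma \ref{lem:variation}). The next theorem collects what we need from the theory of varifolds.

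\begin{thm}[Basic Properties of Solutions]\label{thm:basic}
A solution $E$ can be changed on a null set so that it is the interior of its closure and $\Sigma=\partial E$ has the following properties.
\begin{enumerate}
\item Call a point of $\Sigma$ \emph{regular} if near it $E$ is the subgraph of a $C^{1,1/2}$ function. This holds as soon as $E$ is locally a Lipschitz subgraph. The other points form a compact $\HH^m$-null set. Almost every point is \emph{good}: it is regular and different from $o$, the graph is twice differentiable there, and its pointwise mean curvature is $\Lambda\chi-\gamma c$.
\item Fix a compact part of $\Sigma$ and a smooth conformal metric near it. There is a constant $C$ such that, if a smooth open set disjoint from $\Sigma$ touches this part at a point, then its mean curvature at that point is at least $-C$.
\item In the conformal model, let $A$ be $\Sigma\subset\RR^n$ or $\Sigma\times\Sigma\subset\RR^{2n}$. Let $\Psi$ be smooth on an open subset of the ambient space. For almost every linear function $l$, each local maximum of $(\Psi+l)|_A$ at which $\nabla(\Psi+l)\ne0$ is a good point, or a pair of good points.
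\item $\Lambda>0$.
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{eq:EL}, the multiplicity one varifold of $\partial^*E$ has bounded mean curvature, and this persists under smooth conformal changes of metric. Let $\Sigma$ be its support, and take for $E$ the union of those components of $M\setminus\Sigma$ that the set fills up to measure zero. The monotonicity formula gives $\HH^m(\Sigma\setminus\partial^*E)=0$, and Allard's theorem \cite{allard} shows that the points of $\partial^*E$ are regular. A Lipschitz graph of bounded distributional mean curvature is in $W^{2,p}_{\rm loc}$ for all finite $p$, by the De Giorgi--Nash and Calder\'on--Zygmund estimates. This proves (1). Statement (2) is the barrier principle for varifolds of bounded mean curvature \cite[2.8 and 7.1]{white}.

For (3) we use a theorem of Santilli \cite[Theorem 3.8]{santilli}. Let $A\subset\RR^k$ be the support of a $j$-varifold of bounded mean curvature, with $\HH^j(A)<\infty$, and let $A_0\subset A$ be $\HH^j$-null. The theorem says that the pairs $(w,v)$ with $w\in A_0$, $|v|=1$ and $\dist(w+tv,A)=t$ for some $t>0$ form an $\HH^{k-1}$-null set. It applies to $\Sigma$ and to the product varifold on $\Sigma\times\Sigma$, with $A_0$ the set of points or pairs that are not good. If a maximum as in (3) occurs at $w\in A_0$, then $\nabla l=sv-\nabla\Psi(w)$ for such a pair $(w,v)$ and some $s>0$. These vectors form a Lebesgue null set in $\RR^k$.

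For (4), maximize $|x|^2+l(x)$ over $\overline E$ with $l$ small and generic. We obtain a good point at which a nearly centered geodesic ball touches $E$ from outside. There $H>0$ and $c>0$, so $\Lambda\chi=H+\gamma c>0$.
\end{proof}

Log-convexity enters through the following observation. If $x$ and $y$ are good and $r(x)<r(y)$, then $0\le\gamma(x)\le\gamma(y)$, and so
\begin{equation}\label{eq:compare}
H(y)-H(x)\le\Lambda\big(\chi(y)-\chi(x)\big)+\gamma(y)\big(c(x)^+-c(y)\big).
\end{equation}
The first term on the right is nonpositive. All three theorems will follow from the next statement.

\begin{prop}\label{prop:main}
Every solution is a centered ball or a finite union of disjoint balls in $B_\cR$. In the second case, $\chi$ is constant and $H=\Lambda\chi$ on the boundary of each ball.
\end{prop}

For $z\in M\setminus\{o\}$, let $\Pi_z$ be the hyperplane through $z$ orthogonal to $\nabla r$. Let $\sigma_z$ be the reflection in $\Pi_z$, and let $\Pi_z^+$ be the open side not containing $o$. On $\Pi_z^+$ we have $r>r(z)$ and $r\circ\sigma_z<r$. Conversely, if $r(x)<r(y)$, then the hyperplane bisecting $x$ and $y$ is $\Pi_z$ for a unique $z=z(x,y)$, and $y\in\Pi_z^+$. The map $z(x,y)$ is smooth, and is a local diffeomorphism in each variable separately. Hence
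$$Z(x,y)=r\big(z(x,y)\big)$$
is smooth, with $\nabla_xZ\ne0$ and $\nabla_yZ\ne0$. It is unchanged when $x$ and $y$ are rotated together about $o$.

Suppose that $E$ is a solution and is not a centered ball. Then we may define
\begin{equation}\label{eq:lambda}
\lambda=\sup\{Z(x,y):x\notin E,\ y\in\overline E,\ r(x)<r(y)\}\in(0,\max\nolimits_\Sigma r].
\end{equation}
Since $E$ is open and $\nabla_yZ\ne0$,
\begin{equation}\label{eq:reflect}
\sigma_z(E\cap\Pi_z^+)\subset E\qquad\text{whenever } r(z)\ge\lambda.
\end{equation}
In this situation we shall prove two lemmas.

\begin{lem}[Regularity Lemma]\label{lem:regularity}
Every point of $\Sigma$ with $r\ge\lambda$ is regular, and $c>0$ there.
\end{lem}

\begin{lem}[Contact Lemma]\label{lem:contact}
There is a ball $B$, with center $z$ satisfying $r(z)=\lambda$, such that $B\subset E$ and $\partial B\subset\Sigma$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:main}]
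Suppose that $E$ is not a centered ball, and let $B$ be as in Lemma \ref{lem:contact}. For almost every $y\in\partial B\cap\Pi_z^+$, both $y$ and $x=\sigma_zy$ are good, $\Sigma$ agrees with $\partial B$ near them, and they do not lie on the geodesic through $o$ and $z$. The triangles $ozx$ and $ozy$ have supplementary angles at $z$, so the law of sines gives
$$S(r(x))\sqrt{1-c(x)^2}=S(r(y))\sqrt{1-c(y)^2}>0.$$
As $r(x)<r(y)$ and $c(y)>0$, it follows that $c(y)>|c(x)|$. But $H(x)=H(y)$, so \eqref{eq:compare} forces $\gamma(y)=0$ and $\chi(x)=\chi(y)$. Let $y$ tend to the point of $\partial B$ farthest from $o$; then $x$ tends to the nearest one. We conclude that $B\subset B_\cR$, that $\chi$ is constant on $\partial B$, and that $H=\Lambda\chi$ there.

The reduced boundary of $E\setminus B$ is $\Sigma\setminus\partial B$, up to a null set. Subtracting the first variation formula for $\partial B$ from \eqref{eq:EL}, we see that $E\setminus B$ is either null or a solution with the same $\Lambda$. We can therefore repeat the argument. Each ball removed has mean curvature at most $\Lambda\chi(0)$, which bounds its volume from below. After finitely many steps we are left with a null set or a centered ball. Such a ball is disjoint from $B$, so its radius is less than $\cR$ and $\gamma=0$ on its boundary.
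\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main}, \ref{thm:iso} and \ref{thm:two}]
Proposition \ref{prop:main} and Lemma \ref{lem:variation} give Theorem \ref{thm:two}(1). When $\chi=1$, the balls in a union all have mean curvature $\Lambda$, so they are congruent. Conversely, the sets listed in Theorem \ref{thm:main} satisfy \eqref{eq:weighted} below, and are stationary by \eqref{eq:dper}. This proves Theorem \ref{thm:main}.

For Theorem \ref{thm:two}(2), first let $E$ be a finite union of disjoint balls in $B_\cR$. Let $B'$ be the centered ball of the same Riemannian volume. The area of a geodesic sphere is a strictly concave function of the volume it encloses, so $\Per(B')\le\Per(E)$, with equality only if $E$ is a single ball. Since $\chi$ is nonincreasing, $\Vol(B')\ge\Vol(E)$, and so $B\subset B'$. This proves (2), with its equality case, for such unions.

Next, for any set $F$ and any $L$,
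\begin{equation}\label{eq:truncate}
\Per(F\cap B_L)\le\Per(F).
\end{equation}
Indeed, almost every ray from $o$ meets the complement of $F$ beyond radius $L$, and radial projection onto $\overline{B_L}$ is $1$-Lipschitz and does not increase $f$.

Suppose that $F\subset B_L$ with $B_L$ bounded. Choose a slightly larger bounded ball $B_{L'}$, and modify $\chi$ beyond $L$ so that it decreases to zero exactly at $L'$. Among subsets of $B_{L'}$ with volume $\Vol(F)$, there is one of least perimeter, by compactness. By \eqref{eq:truncate} it minimizes among all sets of that volume, so it is stationary by Lemma \ref{lem:variation}. Proposition \ref{prop:main} and the case of unions show that the centered ball of this volume is also a minimizer. That ball lies in $B_L$, so the inequality in (2) holds for $F$ with the original $\chi$. For unbounded $F$, use \eqref{eq:truncate} and let $L\to\infty$. A set for which equality holds is a minimizer, hence stationary, and is covered by (1) and the case of unions.

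Finally, let $\chi=1$. A local minimizer is stationary, so for Theorem \ref{thm:iso} it remains to exclude unions of two or more congruent balls in $B_\cR$. If their closures are disjoint, we can shrink one and enlarge another inside $B_\cR$, keeping the volume fixed. This lowers the perimeter by strict concavity. If two of them touch, adding a ball of small radius $t$ about the point of contact lowers the perimeter by an amount of order $t^{n-1}$. The volume can then be restored elsewhere at a cost of $O(t^n)$.
\end{proof}

Section 3 proves the Regularity Lemma and Section 4 proves the Contact Lemma. In both, $E$ is a solution which is not a centered ball.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Regularity Lemma}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We view $E$ from points close to $o$, and show that near $\{r\ge\lambda\}$ no ray from such a point can enter $E$. This makes $E$ a Lipschitz subgraph there. A ray that did enter would cut out a chord of $E$ with a distant midpoint. The definition of $\lambda$ forces such chords to be short, and an integral inequality then shows that there are none.

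\subsection{Preliminary Lemmas and Definitions}

Work in the conformal model, scaled so that $B_\lambda$ is the unit ball. In this section $\nu$ is normalized to have Euclidean length one, so that $c=\nu\cdot x/|x|$. Let $L=\max_\Sigma|x|$. Since $1+|x|\rho'/\rho=S'(r)>0$, we can fix $\epsilon\in(0,\frac12)$ so that $\{|x|\le L+2\epsilon\}\subset M$ and
$$\kappa=m\big(1+(1+\epsilon)\rho'(1)/\rho(1)\big)>0.$$
For $e\in\Sph^m$, define logarithmic polar coordinates about the point $-\epsilon e$ by
$$\tau_e(x)=\log\frac{|x+\epsilon e|}{1+\epsilon},\qquad N_e(x)=\frac{x+\epsilon e}{|x+\epsilon e|}.$$
The open ball $\{\tau_e<0\}$, with its center included, contains all of $\overline{B_\lambda}$ except the point $e$. We drop the subscript when $e$ is fixed.

The map $(\tau,N)$ is conformal into the cylinder $\RR\times\Sph^m$. The metric of $M$ is $p^2$ times the product metric, where $p=|x+\epsilon e|\rho(|x|)$. Hence the mean curvature of $\Sigma$ in the cylinder is
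\begin{equation}\label{eq:h}
h=pH-\nu\cdot Y,\qquad Y=m|x+\epsilon e|\,\nabla\log p,\qquad Y(e)=\kappa e.
\end{equation}
Write $\nu'=\nu-(\nu\cdot N)N$ for the component of the normal tangent to $\Sph^m$.

By Theorem \ref{thm:basic}(1) and the area formula, for almost every $\theta\in\Sph^m$ the line $\RR\times\{\theta\}$ meets $\Sigma$ only at regular points, and transversally. A \emph{chord} is a component of the intersection of $E$ with such a line. For a chord with lower end $x$ and upper end $y$, put
\begin{gather*}
\zeta=\tfrac12\big(\tau(x)+\tau(y)\big),\qquad d=\tau(y)-\tau(x),\\
\alpha=\nu(y)\cdot N>0,\qquad\beta=-\nu(x)\cdot N>0,\\
D^2=(\alpha-\beta)^2+|\nu'(y)-\nu'(x)|^2.
\end{gather*}
A chord with no lower end has $\zeta=-\infty$. Given $\delta\in(0,1)$, call a chord \emph{high} if $\zeta>-\delta$.

\begin{lem}\label{lem:short}
There are numbers $\eta=\eta(\delta)\ge\delta$, tending to $0$ with $\delta$, such that for every $e$, every high chord lies within Euclidean distance $\eta$ of $e$.
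\end{lem}

\begin{proof}
Consider two points $x,y\in\Sigma$ on the same line, with $\tau(x)<\tau(y)$ and mean height $\zeta$. They are inverse to each other in the boundary of the ball $B'=\{\tau<\zeta\}$, which is bounded in $M$ by the choice of $\epsilon$. They are also inverse in their bisecting hyperplane. Thus $B'$ and the side of the bisector containing $x$ are both sublevel sets of $w\mapsto|w-x|/|w-y|$. The second of these is not bounded in $M$, so it contains $\overline{B'}$. In particular, the bisector misses $\overline{B'}$. If $o\in B'$, we also get $r(x)<r(y)$, and by \eqref{eq:lambda} the bisector meets $\overline{B_\lambda}$.

Now take directions $e_k\to e$ and chords with ends $x_k\to x$ and $y_k\to y$, such that $\zeta_k\to\zeta\ge0$. It suffices to show that $x=y=e$. A subsequence of the bisectors converges to a hyperplane $\Pi$ that meets $\overline{B_\lambda}$ and misses the open ball $B'=\{\tau_e<\zeta\}$. This forces $\zeta=0$ and $\Pi\cap\overline{B'}=\{e\}$. If $x\ne y$, then $\Pi$ is their bisector and misses $\overline{B'}$, a contradiction. Hence $x=y\in\Pi\cap\overline{B'}$.
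\end{proof}

\subsection{The Chord Inequality}

If all chords had their ends on two smooth graphs, the following would be an integration by parts. The point is that folds and singularities contribute with the right sign.

\begin{prop}[Chord Inequality]\label{prop:chord}
For every $e$ and $\delta$, with the sums taken over the high chords on the line through $\theta$,
$$\int_{\Sph^m}\sum(\zeta+\delta)\big(h(y)-h(x)\big)\,d\theta\ \ge\ \int_{\Sph^m}\sum\Big(\frac1\alpha+\frac1\beta\Big)\frac{D^2}4\,d\theta.$$
\end{prop}

\begin{proof}
Since $\tau$ is bounded above on $E$, we can fix a compact slab of the cylinder whose interior contains every chord with $\zeta\ge-1$ and every point of $\overline E$ with $\tau\ge-1$. Only the part of $\Sigma$ in this slab will be used, and $h$ is bounded there. Let $G$ be the set of $\theta$ whose lines meet this part only at regular points, and transversally. It is open and has full measure.

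Locally on $G$, the heights of the ends of the chords are $C^1$ functions of $\theta$, and
\begin{gather*}
\nabla\tau(y)=-\nu'(y)/\alpha,\qquad\nabla\tau(x)=\nu'(x)/\beta,\\
\dv\nu'(y)=h(y),\qquad\dv\nu'(x)=h(x).
\end{gather*}
Here $\nabla$ and $\dv$ are taken on $\Sph^m$. Using $|\nu'(y)|^2=1-\alpha^2$ and $|\nu'(x)|^2=1-\beta^2$, we get
\begin{equation}\label{eq:Q}
Q:=\big(\nu'(x)-\nu'(y)\big)\cdot\nabla\zeta=\Big(\frac1\alpha+\frac1\beta\Big)\frac{D^2}4.
\end{equation}

Fix a level $t>-1$. The statements below hold for almost every such $t$. Let $U$ and $\Sigma_t$ be the slices of $E$ and $\Sigma$ at height $t$, regarded as subsets of $\Sph^m$, and let
$$u(\theta)=\min\{|s|:(t+s,\theta)\notin E\}.$$
This function is bounded, lower semicontinuous, and positive exactly on $U$. Over $U\cap G$ it is the distance from $(t,\theta)$ to the nearer end of the chord through that point. It is $C^1$ there, except on the null set where $\zeta=t$. The field $T=-\nabla u/\sqrt{1+|\nabla u|^2}$ equals $\nu'(y)$ where $\zeta<t$, and $\nu'(x)$ where $\zeta>t$. Hence, on $U\cap G$,
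\begin{equation}\label{eq:divT}
\dv T=\big(h(y)1_{\{\zeta<t\}}+h(x)1_{\{\zeta>t\}}\big)\,d\theta+\frac{Q}{|\nabla\zeta|}\,\HH^{m-1}|_{\{\zeta=t\}}.
\end{equation}

\emph{Step 1: $\dv T\ge-C$ in the sense of distributions on all of $U$.}
Suppose that a smooth function $v$ touches $u$ from below at a point of $U$. Then, locally, $\{|\tau-t|<v\}$ lies in $E$ and touches $\Sigma$. By Theorem \ref{thm:basic}(2),
\begin{equation}\label{eq:visc}
-\dv\frac{\nabla v}{\sqrt{1+|\nabla v|^2}}\ge-C
\end{equation}
at that point.

Let $u_k(\theta)=\min_{\theta'}\{u(\theta')+k\dist(\theta,\theta')^2\}$. On a compact subset of $U$, for large $k$, the function $u_k$ is semiconcave, and the minimum is attained at nearby points $\theta'\in U$. Let $R$ be the rotation in the plane of $\theta$ and $\theta'$ that takes $\theta$ to $\theta'$. It moves no point by more than $\dist(\theta,\theta')$. So if $v$ touches $u_k$ from below at $\theta$, then $v\circ R^{-1}-k\dist(\theta,\theta')^2$ touches $u$ from below at $\theta'$.

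It follows that $u_k$ satisfies \eqref{eq:visc} wherever it is twice differentiable, hence almost everywhere. Since its Hessian is bounded above, mollification and Fatou's lemma give \eqref{eq:visc} for $u_k$ in the sense of distributions. Finally, $\nabla u_k\to\nabla u$ almost everywhere on the open set where $u$ is $C^1$, and Step 1 follows by dominated convergence. Thus $\dv T$ is a measure on $U$, and it is nonnegative on the null set $U\setminus G$.

\emph{Step 2: $(\dv T)(U)\le\int_{\Sigma_t}|\nu'|\,d\HH^{m-1}$.}
By the coarea formula and Eilenberg's inequality, $\HH^{m-1}(\Sigma_t)$ is finite, and the compact set $K$ of points of $\Sigma_t$ that are singular or have $\nu'=0$ is $\HH^{m-1}$-null. Covering $K$ by small balls gives cutoffs $0\le\psi_j\le1$ that vanish near $K$, tend to $1$ off $K$, and satisfy $\int|\nabla\psi_j|\to0$.

Near a point $\theta_0\in\Sigma_t\setminus K$, the set $U$ is a $C^1$ domain with boundary $\Sigma_t$, and
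$$\limsup_{U\ni\theta\to\theta_0}|T(\theta)|\le|\nu'(t,\theta_0)|.$$
Indeed, this is trivial if $|\nu'|=1$. Otherwise $\Sigma$ is a $C^1$ graph near $(t,\theta_0)$, and the nearer end of the chord lies on this graph. Testing with $\xi_k=\psi_j\min\{1,(k\dist(\cdot,\Sph^m\setminus U)-1)^+\}$ therefore gives
$$\limsup_{k\to\infty}\int\xi_k\,d(\dv T)\le\int|\nabla\psi_j|+\int_{\Sigma_t}|\nu'|\,d\HH^{m-1}.$$
Step 2 follows from Fatou's lemma for the nonnegative measure $\dv T+C\,d\theta$.

\emph{Step 3.}
Apply the first variation formula in the cylinder to the fields $\varphi(\tau)\partial_\tau$. Their tangential divergence is $\varphi'(\tau)|\nu'|^2$. By the coarea and area formulas,
$$\int_{\Sigma_t}|\nu'|\,d\HH^{m-1}=\int_{\Sigma\cap\{\tau>t\}}h\,\nu\cdot N=\int_{\Sph^m}\Big(\sum_{\tau(y)>t}h(y)-\sum_{\tau(x)>t}h(x)\Big)d\theta.$$
By Steps 1 and 2, this is at least the total mass of \eqref{eq:divT}. Move the absolutely continuous part of \eqref{eq:divT} to the other side. A chord that crosses level $t$ and has $\zeta<t$ then contributes nothing, while each chord with $\zeta>t$ contributes $h(y)-h(x)$. Hence
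$$\int_{\Sph^m}\sum_{\zeta>t}\big(h(y)-h(x)\big)\,d\theta\ge\int_{\{\zeta=t\}}\frac Q{|\nabla\zeta|}\,d\HH^{m-1}.$$
Integrate over $t>-\delta$, and use the coarea formula and \eqref{eq:Q}.
\end{proof}

\subsection{Proof of Regularity Lemma}

Let $\delta$ be small. Constants $C$ will not depend on $e$, on $\delta$, or on the chord. Put $p_0=p(e)=(1+\epsilon)\rho(1)$.

Consider a high chord with good ends. By Lemma \ref{lem:short}, along it $N$ and $x/|x|$ are close to $e$, $Y$ is close to $\kappa e$, and $p$ is close to $p_0$. In particular $r(x)<r(y)$, so
$$H(x)-H(y)\ge\gamma(y)c(y)-\gamma(x)c(x)\ge\gamma(x)\big(c(y)-c(x)\big)-\gamma(y)c(y)^-.$$
Since $\nu(y)-\nu(x)=(\alpha+\beta)N+O(D)$ and $|y-x|\le Cd$, we also have
\begin{align*}
c(y)-c(x)&\ge\tfrac34(\alpha+\beta)-C(D+d),\\
\nu(y)\cdot Y(y)-\nu(x)\cdot Y(x)&\ge\tfrac\kappa2(\alpha+\beta)-C(D+d).
\end{align*}
The functions $H$ and $\gamma$ are bounded, so \eqref{eq:h} gives
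$$h(x)-h(y)\ge\tfrac\kappa2(\alpha+\beta)+\tfrac{p_0}2\gamma(x)\beta-2p_0\gamma(y)c(y)^--C(D+d).$$
Put $\phi=\zeta+\delta$, so that $0<\phi\le2\eta$. For small $\delta$,
$$C\phi D\le\frac{D^2}{4\alpha}+C^2\phi^2\alpha\le\frac{D^2}{4\alpha}+\frac\kappa4\phi\alpha.$$
Insert the last two estimates in the Chord Inequality and integrate over $e$. This gives
\begin{multline}\label{eq:gainloss}
\iint\sum\phi\,\Big(\frac\kappa2+\frac{p_0}2\gamma(x)\Big)\beta\,d\theta\,de\\
\le\iint\sum\phi\,\Big[\Big(Cd-\frac\kappa4\alpha\Big)^++2p_0\gamma(y)c(y)^-\Big]d\theta\,de.
\end{multline}
Both sides are finite, because $\Sigma$ has finite area.

We now absorb the right side into the left. The reason this works is that an upper end which contributes on the right becomes a lower end when the viewpoint is moved. Let $w=(\tau_e+\delta)^+$ and $a=\nu\cdot N_e$, both functions on $\Sigma\times\Sph^m$. For a high chord,
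$$w(x)\le\phi\le w(y)\qquad\text{and}\qquad d\le2w(y).$$
Along $\Sigma$ we have $d\theta=|a|\,|x+\epsilon e|^{-m}d\HH^m$, with $\HH^m$ now Euclidean. Write $d\mu=w\,|x+\epsilon e|^{-m}de$ and $\Sigma'=\Sigma\cap\{||x|-1|\le\eta\}$. The right side of \eqref{eq:gainloss} is at most
$$\int_{\Sigma'}\int\Big[\Big(2Cw-\frac\kappa4a\Big)^++2p_0\gamma c^-\Big]a^+\,d\mu\,d\HH^m.$$
We estimate the inner integral at each point of $\Sigma'$ by an elementary computation (Appendix, Lemma \ref{lem:average}). For small $\delta$, it shows that the last expression is at most
$$\int_{\Sigma'}\int\Big(\frac\kappa4+\frac{p_0}2\gamma\Big)(a^-)^2\,d\mu\,d\HH^m\le\iint\sum\phi\,\Big(\frac\kappa4+\frac{p_0}2\gamma(x)\Big)\beta\,d\theta\,de.$$
This last inequality holds because, on almost every line, a point with $a<0$ and $w>0$ is the lower end of a high chord.

Comparing with \eqref{eq:gainloss}, we find that $\iint\sum\phi\beta\,d\theta\,de=0$. So for almost every $(e,\theta)$ there is no high chord. By continuity,
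$$\nu\cdot N_e\ge0\quad\text{for every $e$, at every regular point with }\tau_e>-\delta.$$

Let $x_0\in\Sigma$ with $|x_0|\ge1$, and put $e_0=x_0/|x_0|$. Then $\tau_e(x)>-\delta$ for all $(e,x)$ near $(e_0,x_0)$. The map $e\mapsto N_e(x_0)$ is a local diffeomorphism fixing $e_0$. Hence there is a neighborhood of $x_0$ in which $\nu\cdot N\ge0$ on $\partial^*E$, for all $N$ in a fixed neighborhood of $e_0$. There the function $1_E$ is nonincreasing in an open cone of directions, so $E$ is a Lipschitz subgraph. Thus $x_0$ is regular, and $c(x_0)=\nu\cdot e_0>0$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Contact Lemma}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Choose a maximizing sequence $(x_k,y_k)$ in \eqref{eq:lambda} such that $y_k\to y_\infty$ and $z(x_k,y_k)\to z_0$. Then $r(z_0)=\lambda$. Write $\Pi$, $\Pi^+$ and $\sigma$ for the objects attached to $z_0$, and define the \emph{contact set}
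$$\Gamma=\{y\in\overline E\cap\Pi^+:\sigma y\notin E\}.$$
It is relatively closed in $\Pi^+$, and \eqref{eq:reflect} shows that $\Gamma$ and $\sigma\Gamma$ lie in $\Sigma$. By the Regularity Lemma, $\Sigma\cap\Pi^+$ is a $C^1$ hypersurface on which $c>0$. We do not know that the points of $\sigma\Gamma$ are regular, and shall not need to.

We begin with a restriction on the normal.

\begin{lem}\label{lem:cone}
Let $y\in\Sigma$, and let $N$ be a unit vector at $y$ with $S(r(y))\langle N,\nabla r\rangle\ge S(\lambda)$. Then $y$ is regular and $\langle\nu,N\rangle\ge0$.
\end{lem}

\begin{proof}
The hypothesis implies that $r(y)\ge\lambda$, so $y$ is regular. The hyperplane through $y$ orthogonal to $N$ is some $\Pi_z$, with $N$ pointing into $\Pi_z^+$. By the law of sines, $S(r(z))=S(r(y))\langle N,\nabla r\rangle$, so $r(z)\ge\lambda$. If $\langle\nu,N\rangle<0$, then $\exp_y(tN)\in E$ and $\exp_y(-tN)\notin E$ for small $t>0$. This contradicts \eqref{eq:reflect}.
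\end{proof}

\begin{prop}\label{prop:nonempty}
$\Gamma$ is not empty.
\end{prop}

\begin{proof}
Suppose that it is. Then $y_\infty\in\Pi$, so $x_k\to y_\infty$ as well, and $y_\infty\in\Sigma$. Let $N$ be the unit normal of $\Pi$ at $y_\infty$ pointing into $\Pi^+$. By Lemma \ref{lem:cone}, $y_\infty$ is regular and $\langle\nu,N\rangle\ge0$. The directions of the segments from $x_k\notin E$ to $y_k\in\overline E$ converge to $N$, so $\langle\nu,N\rangle\le0$. Hence $\nu$ is tangent to $\Pi$.

Use a conformal model centered at $y_\infty$, with coordinates $(\xi,\xi_n)\in\RR^m\times\RR$. Arrange that $\Pi^+=\{\xi_1>0\}$, that $\sigma$ changes the sign of $\xi_1$, and that $E$ is locally $\{\xi_n<u(\xi)\}$ with $\nabla u(0)=0$. Put
$$\tilde u(\xi)=u(-\xi_1,\xi_2,\dots,\xi_m),\qquad v=\tilde u-u.$$
By \eqref{eq:reflect} and the emptiness of $\Gamma$, we have $v>0$ for $\xi_1>0$. Also $v=0$ on $\{\xi_1=0\}$ and $\nabla v(0)=0$, so $v=o(\xi_1)$ as $\xi\to0$.

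For small $\xi$ with $\xi_1>0$, consider the points $y=(\xi,u(\xi))$ and $x=\sigma(\xi,\tilde u(\xi))$ of $\Sigma$. Let $r^*=r\circ\sigma$. The difference $r(y)-r^*(y)$ is at least a fixed positive multiple of $\xi_1$, while $|x-\sigma y|=v$. Hence $r(x)<r(y)$.

The unit vector at $y$ in the direction of $\nabla r-\nabla r^*$ satisfies the hypothesis of Lemma \ref{lem:cone} (Appendix, Lemma \ref{lem:triangle}). Therefore
$$c(y)\ge\langle\nu(y),\nabla r^*(y)\rangle\ge c(x)-C(v+|\nabla v|).$$
Since also $c(y)>0$, inequality \eqref{eq:compare} gives $H(y)-H(x)\le C(v+|\nabla v|)$ for almost every $\xi$. The conformal factor is invariant under $\sigma$ and $H$ is bounded, so the same bound holds for the Euclidean mean curvatures. Subtracting the equations of the two graphs, we obtain
$$\dv(A\nabla v)\le C(v+|\nabla v|)$$
weakly in a half-ball, where the matrix $A$ is symmetric, uniformly elliptic and H\"older continuous up to the boundary. Hopf's boundary point lemma holds for positive $C^1$ supersolutions of such operators with bounded lower order coefficients \cite{sabina}. It gives $\partial_1v(0)>0$, a contradiction.
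\end{proof}

The next proposition is a strong maximum principle for $Z$. It is here that we use rotations about $o$.

\begin{prop}\label{prop:open}
$\Gamma$ is open in $\Sigma\cap\Pi^+$.
\end{prop}

\begin{proof}
Suppose not. Take a point of $\Sigma\setminus\Gamma$ very close to a point of $\Gamma$, and let $y_0$ be a point of $\Gamma$ nearest to it. Since $\Sigma\cap\Pi^+$ is $C^1$, the segment joining the two is not normal to $\Sigma$ at $y_0$. Let $\varrho$ be the distance from the midpoint of this segment. Then $\varrho|_\Gamma$ has a strict minimum at $y_0$, and the tangential gradient of $\varrho$ at $y_0$ is not zero.

Fix a small compact neighborhood $\mathcal U$ of $(\sigma y_0,y_0)$ on which $r(x)<r(y)$, $r(y)>\lambda$ and $\varrho(y)>0$. Let $\mathcal K$ be the set of $(x,y)\in\mathcal U$ with $x\notin E$ and $y\in\overline E$. The maximum of $Z$ on $\mathcal K$ is $\lambda$.

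Below we meet a constant $C_0$ that depends only on $Z|_{\mathcal U}$ and $\sup|H|$. Choose $K$ so large that $\psi_0=e^{-K\varrho}$ satisfies
\begin{equation}\label{eq:barrier}
\tr_{T\Sigma}\nabla^2\psi_0-C_0|\nabla\psi_0|\ge b_0>0
\end{equation}
on a neighborhood of $y_0$ in $\Sigma$. Set
$$\psi(x,y)=\psi_0(y)-K'\dist\big(z(x,y),z_0\big)^2.$$
The pairs in $\mathcal K$ with $z(x,y)=z_0$ have $y\in\Gamma$. So as $K'\to\infty$, the maximum points of $\psi$ on $\mathcal K\cap\{Z=\lambda\}$ converge to $(\sigma y_0,y_0)$. Fix $K'$ so large that all of them are interior to $\mathcal U$ and have $y$ in the interior of the neighborhood where \eqref{eq:barrier} holds.

For small $t>0$, let $(x,y)$ maximize
$$F=Z+t\psi+l$$
on $\mathcal K$, where $l$ is a generic linear function of norm at most $t^2$. As $t\to0$, these pairs accumulate only at the maximum points just described. Since $\nabla_xF$ and $\nabla_yF$ do not vanish, $x$ and $y$ lie on $\Sigma$. By Theorem \ref{thm:basic}(3), both are good. The first order conditions are
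\begin{equation}\label{eq:first}
\nabla_yF=a\,\nu(y),\qquad\nabla_xF=-b\,\nu(x),
\end{equation}
where $a$ and $b$ lie between two positive constants determined by $Z|_{\mathcal U}$. For any orthonormal bases $(v_i)$ of $T_x\Sigma$ and $(v_i')$ of $T_y\Sigma$, the second order conditions give
\begin{equation}\label{eq:second}
aH(y)-bH(x)\ge\sum_{i=1}^m\nabla^2F\big((v_i,v_i'),(v_i,v_i')\big).
\end{equation}

Let $\sigma'$ be the reflection that exchanges $x$ and $y$. Its graph $\{(\sigma'y',y')\}$ is totally geodesic in the product, and $z(\cdot,\cdot)$ is constant on it near $(x,y)$. So along the graph, $F$ equals $t\psi_0+l$ plus a constant. Differentiating once along the graph and using \eqref{eq:first}, we get
$$|a\,\nu(y)-b\,\sigma'_*\nu(x)|\le\varepsilon:=t|\nabla\psi_0(y)|+O(t^2).$$
Thus $|a-b|\le\varepsilon$, and the bases can be chosen with $|v_i-\sigma'_*v_i'|\le C\varepsilon$. Replacing $v_i$ by $\sigma'_*v_i'$ changes the sum in \eqref{eq:second} by at most $C\varepsilon$, and turns it into $t\tr_{T_y\Sigma}\nabla^2\psi_0+O(t^2)$. For small $t$ these constants $C$ depend only on $Z|_{\mathcal U}$. Therefore, with $C_0$ as announced,
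\begin{equation}\label{eq:lower}
a\big(H(y)-H(x)\big)\ge t\big(\tr_{T_y\Sigma}\nabla^2\psi_0-C_0|\nabla\psi_0|\big)-O(t^2)\ge b_0t-O(t^2).
\end{equation}

On the other hand, $Z$ is rotation invariant. So \eqref{eq:first} gives
$$a\langle X(y),\nu(y)\rangle-b\langle X(x),\nu(x)\rangle=O(t)$$
for every infinitesimal rotation $X\in\mathfrak{so}(n)$ about $o$ of norm one. The functional $X\mapsto\langle X,\nu\rangle$ has norm $S(r)s$, where $s=\sqrt{1-c^2}$. Since $a-b=O(t)$, we obtain
$$S(r(y))\,s(y)=S(r(x))\,s(x)+O(t).$$
On $\mathcal U$, the ratio $S(r(x))/S(r(y))$ is at most a constant $q<1$. Hence
$$s(y)^2\le\big(q\,s(x)+O(t)\big)^2\le s(x)^2+O(t^2).$$
As $c(y)$ is bounded below by a positive constant, this gives $|c(x)|-c(y)\le O(t^2)$. By \eqref{eq:compare}, $H(y)-H(x)\le O(t^2)$, which contradicts \eqref{eq:lower} for small $t$.
\end{proof}

\begin{proof}[Proof of Contact Lemma]
Let $y\in\Gamma$ and $x=\sigma y$. The function $Z(x,\cdot)$ is at most $\lambda$ on $\overline E$ near $y$, with equality at $y$. Hence $\Sigma$ is tangent at $y$ to the level set
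$$W=\{\sigma_zx:r(z)=\lambda,\ z\text{ near }z_0\}.$$
The hyperplanes $\Pi_z$ occurring here are tangent to $\partial B_\lambda$, so $\dist(\sigma_zz_0,z_0)=O(\dist(z,z_0)^2)$. Consequently
$$\dist(\sigma_zx,z_0)=\dist(x,\sigma_zz_0)=\dist(y,z_0)+O(\dist(z,z_0)^2).$$
Thus $W$, and with it $\Sigma$, is tangent at $y$ to a geodesic sphere about $z_0$.

By Propositions \ref{prop:nonempty} and \ref{prop:open}, $\Gamma$ is a nonempty $C^1$ hypersurface, and we have just shown that $\dist(\cdot,z_0)$ is locally constant on it. A component of $\Gamma$ is therefore open and closed in $\partial B\cap\Pi^+$ for some ball $B$ about $z_0$, and so equals this connected set. Since $\sigma\Gamma\subset\Sigma$ and $\Sigma$ is closed, $\partial B\subset\Sigma$. In particular $\partial B\subset M$, and as $z_0\in M$, the ball $B$ is bounded in $M$.

It remains to show that each $x\in B$ lies in $E$. Move $z$ outward along the ray from $o$ through $z_0$. Start at $z_0$ if $x\notin\Pi^+$, and otherwise start at the position where $x\in\Pi_z$. The point $\sigma_zx$ starts in $B$, and afterwards lies in $\Pi_z^+$, where $r>r(z)$. So it reaches some $y\in\partial B\subset\overline E$ at a position with $r(z)>\lambda$. Then $Z(x,y)>\lambda$, and \eqref{eq:lambda} forces $x\in E$.
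\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix: Computations}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first derive the Euler--Lagrange equation, allowing $g$ to have corners.

\begin{lem}\label{lem:variation}
A local minimizer with $0<\Vol(E)<\Vol(M)$ is stationary. Every stationary set is a solution.
\end{lem}

\begin{proof}
The assumption on the volume provides a field $X'$ with $\delta\Vol(X')\ne0$. If $\delta\Vol(X)=0$, we can flow along $X$ for time $t$ and restore the volume by flowing along $X'$ for a time $o(t)$. Since $f$ is locally Lipschitz, the second step changes the perimeter by $o(t)$. This proves the first claim.

Write $X_r=\langle X,\nabla r\rangle$. With all integrals taken over $\partial^*E$, we have $\delta\Vol(X)=\int f\chi\langle X,\nu\rangle$ and
\begin{equation}\label{eq:dper}
\delta\Per(X)=\int f\big(\dv_{\partial^*E}X+g_-'X_r\big)+\int f(g_+'-g_-')X_r^+.
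\end{equation}
Let $E$ be stationary. On the kernel of $\delta\Vol$, the negative of the first integral is a linear functional bounded above by the second. Apply the Hahn--Banach theorem in $L^1(f(g_+'-g_-')\,d\HH^m)$. It shows that this functional equals $\int f(g_+'-g_-')\vartheta X_r$ for some function $0\le\vartheta\le1$. Put $\gamma=g_-'+\vartheta(g_+'-g_-')$. Then there is a constant $\Lambda$ such that, for all $X$,
\begin{equation}\label{eq:weighted}
\int f\big(\dv_{\partial^*E}X+\gamma X_r\big)=\Lambda\int f\chi\langle X,\nu\rangle.
\end{equation}

Choose smooth functions $g_k\to g$, constant near $0$, whose derivatives are locally uniformly bounded and converge to $g'$ wherever it exists. Replace $X$ by $e^{-g_k(r)}X$ in \eqref{eq:weighted}. The tangential gradient of $r$ vanishes almost everywhere on the part of $\partial^*E$ that lies in the countably many spheres where $g$ has a corner. So in the limit we get \eqref{eq:EL} for compactly supported $X$.

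It remains to prove that $E$ is bounded when $M$ is Euclidean or hyperbolic. Since $E$ has finite Riemannian volume, it is enough to bound $\partial^*E$. If $g'$ is bounded, then so is $H$. By the monotonicity formula, a unit ball about any point of $\partial^*E$ then contains a definite amount of area, and the total area is finite.

If $g'$ is unbounded, choose $r_0$ so that $\gamma\ge|\Lambda|\chi+1$ for $r\ge r_0$. Let $\varphi$ be smooth, supported in $[r_0,k+2]$, nondecreasing on $[r_0,k]$ and equal to $1$ on $[r_0+1,k]$, with $\varphi\ge0$ and $\varphi'\ge-1$. The tangential divergence of $X=\varphi(r)\nabla r$ is at least $\varphi'(1-c^2)$. So \eqref{eq:weighted} gives
$$\int f\varphi\le\int_{\partial^*E\cap\{r>k\}}f.$$
The right side tends to $0$ as $k\to\infty$, so $\partial^*E\subset\{r\le r_0+1\}$.
\end{proof}

Next we prove the averaging estimate used for the Regularity Lemma.

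\begin{lem}\label{lem:average}
Fix $\epsilon$ and $\kappa$ as in Section 3, and fix $C_1>0$. Suppose that $0<\delta\le\eta$, with $\eta$ small enough. Let $||x|-1|\le\eta$ and let $\nu$ be a unit vector. Put $c=\nu\cdot x/|x|$, and consider the functions $w=(\tau_e(x)+\delta)^+$ and $a=\nu\cdot N_e(x)$ of $e\in\Sph^m$. With $d\mu=w\,|x+\epsilon e|^{-m}de$, we have
$$4c^-\int a^+d\mu\le\int(a^-)^2d\mu$$
and
$$\int\Big(C_1w-\frac\kappa4a\Big)^+a^+d\mu\le\frac\kappa4\int(a^-)^2d\mu.$$
\end{lem}

\begin{proof}
Let $\omega=x/|x|$. The support of $w$ is a cap about $\omega$, possibly empty, whose radius is $o(1)$ as $\eta\to0$. On a fixed cap about $\omega$, the map $e\mapsto N=N_e(x)$ is a diffeomorphism with uniform bounds, and it commutes with the orthogonal maps fixing $\omega$. Use $N$ as the variable, and extend $w$ by zero. Then $d\mu=wJ\,dN$, where $w$ and $J$ depend only on $N\cdot\omega$, and $J$ lies between two positive constants. The function $\tau_e(x)$ has a critical point at $N=\omega$, so both the maximum and the Lipschitz constant of $w$ are $o(1)$.

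For the first inequality we may assume that $c<0$. The involution $\hat N=2(N\cdot\omega)\omega-N$ preserves $\mu$, and $N\cdot\omega\ge\frac12$ on the support of $\mu$. If $\nu\cdot N>0$, then
$$\big((\nu\cdot\hat N)^-\big)^2=\big(2(N\cdot\omega)|c|+\nu\cdot N\big)^2\ge4|c|\,\nu\cdot N.$$
Integrating gives the claim.

For the second inequality, write $N=v\cos\vartheta+\nu\sin\vartheta$, where $v$ is a unit vector orthogonal to $\nu$ and $|\vartheta|\le\pi/2$. Then $a=\sin\vartheta$ and $dN=\cos^{m-1}\vartheta\,d\vartheta\,dv$. We compare the two integrals in $\vartheta$ for each fixed $v$. Let $w_0$ be the value of $w$ at $\vartheta=0$.

Where the left integrand is nonzero,
$$0<\tfrac\kappa4\sin\vartheta<C_1w\le C_1\big(w_0+o(1)\vartheta\big).$$
So $0<\vartheta\le Cw_0$ and $w\le2w_0$ there, and the left integral is at most $C_2w_0^4$. Now fix a large number $k$. For small $\eta$ we have $kw_0\le1$, and $w\ge w_0/2$ for $-kw_0\le\vartheta\le0$. Hence the right side is at least $c_2k^3w_0^4$. The constants $C_2$ and $c_2>0$ do not depend on $k$, so it suffices to choose $k$ with $c_2k^3\ge C_2$.
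\end{proof}

The following was used in the proof of Proposition \ref{prop:nonempty}.

\begin{lem}\label{lem:triangle}
Let $r(z)=\lambda$ and $r^*=r\circ\sigma_z$. If $y\in\Pi_z^+$ is close enough to a given point of $\Pi_z\cap M$, then the unit vector $N$ at $y$ in the direction of $\nabla r-\nabla r^*$ satisfies $S(r)\langle N,\nabla r\rangle\ge S(\lambda)$.
\end{lem}

\begin{proof}
The triangle with vertices $y$, $o$ and $\sigma_zo$ has sides $r$, $r^*$ and $2\lambda$. If $\theta$ is its angle at $y$, then $\langle N,\nabla r\rangle=\sin(\theta/2)$. Put $2t=r-r^*>0$. The half-angle formula gives
$$S(r)^2\sin^2\frac\theta2=\frac{S(r)}{S(r^*)}\,S(\lambda+t)S(\lambda-t)=\frac{S(r)}{S(r-2t)}\big(S(\lambda)^2-S(t)^2\big).$$
As $t\to0$ this is $S(\lambda)^2\big(1+2tS'(r)/S(r)+O(t^2)\big)$, which exceeds $S(\lambda)^2$ for small $t>0$.
\end{proof}

Finally, we show that stability does not imply minimality for two densities.

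\begin{lem}\label{lem:example}
On $\RR^n$, let $g=r^4$ and $\chi=(1+4r^4/m)^{1/2}$. With perimeter density $f=e^g$ and volume density $f\chi$, every centered ball is strictly stable, but small centered balls are not isoperimetric.
\end{lem}

\begin{proof}
The sphere $\partial B_r$ is critical for $\Per-\Lambda\Vol$ when $\Lambda\chi=m/r+g'$. The second variation of this functional, for normal speed $\varphi$, is
$$f\int_{\partial B_r}|\nabla\varphi|^2+\Big(g''-\frac m{r^2}-\Big(\frac mr+g'\Big)\frac{\chi'}\chi\Big)\varphi^2.$$
Here $g''=12r^2$ and $(m/r+g')\chi'/\chi=8r^2$. If $\varphi$ has mean zero, then $\int|\nabla\varphi|^2\ge mr^{-2}\int\varphi^2$, so the second variation is at least $4r^2f\int\varphi^2$.

For balls shrinking to a point at distance $t$ from the origin, $\Per^n/\Vol^m$ tends to its unweighted value multiplied by
$$\frac{f(t)}{\chi(t)^m}=1-t^4+O(t^8).$$
For a small fixed $t>0$, this is less than the value $1$ at the origin. Small balls about such a point therefore have less perimeter than centered balls of the same volume.
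\end{proof}

\begin{thebibliography}{99}

\bibitem{alexandrov}
A.~D. Alexandrov, \emph{A characteristic property of spheres}, Ann. Mat. Pura Appl. \textbf{58} (1962), 303--315.

\bibitem{allard}
W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972), 417--491.

\bibitem{bx1}
J.~Bai and C.~Xia, \emph{An Alexandrov-type theorem in warped product manifolds with radial density}, arXiv:2608.08548.

\bibitem{bx2}
J.~Bai and C.~Xia, \emph{Stable constant weighted mean curvature hypersurfaces in anti-Gaussian space}, arXiv:2608.22225.

\bibitem{bx3}
J.~Bai and C.~Xia, \emph{Alexandrov's theorem in the anti-Gaussian space: A Reilly-formula approach}, arXiv:2611.06406.

\bibitem{brock}
F.~Brock, \emph{Continuous Steiner-symmetrization}, Math. Nachr. \textbf{172} (1995), 25--48.

\bibitem{chambers}
G.~R. Chambers, \emph{Proof of the Log-Convex Density Conjecture}, J. Eur. Math. Soc. \textbf{21} (2019), 2301--2332.

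\bibitem{cg}
B.~Chow and R.~Gulliver, \emph{Aleksandrov reflection and nonlinear evolution equations, I: The $n$-sphere and $n$-ball}, Calc. Var. Partial Differential Equations \textbf{4} (1996), 249--264.

\bibitem{cil}
M.~G. Crandall, H.~Ishii, and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.

\bibitem{dm}
M.~G. Delgadino and F.~Maggi, \emph{Alexandrov's theorem revisited}, Anal. PDE \textbf{12} (2019), 1613--1642.

\bibitem{dhkpz}
L.~Di~Giosia, J.~Habib, L.~Kenigsberg, D.~Pittman, and W.~Zhu, \emph{Balls isoperimetric in $\RR^n$ with volume and perimeter densities $r^m$ and $r^k$}, arXiv:1610.05830.

\bibitem{flz}
S.~Fan, G.-D. Li, and J.~Zhang, \emph{Symmetry and symmetry breaking for the general-$p$ Caffarelli--Kohn--Nirenberg inequality}, arXiv:2611.38792.

\bibitem{fk}
W.~M. Feldman and I.~C. Kim, \emph{Dynamic stability of equilibrium capillary drops}, Arch. Ration. Mech. Anal. \textbf{211} (2014), 819--878.

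\bibitem{hhw}
R.~Haslhofer, O.~Hershkovits, and B.~White, \emph{Moving plane method for varifolds and applications}, arXiv:2003.01505.

\bibitem{js}
F.~Johne and L.~Silini, \emph{Alexandrov theorem for constant weighted mean curvature surfaces}, arXiv:2608.05119.

\bibitem{maggi}
F.~Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem{ms}
F.~Maggi and M.~Santilli, \emph{Rigidity and compactness with constant mean curvature in warped product manifolds}, arXiv:2303.03499.

\bibitem{mcg}
I.~McGillivray, \emph{An isoperimetric inequality in the plane with a log-convex density}, arXiv:1612.07052.

\bibitem{rcbm}
C.~Rosales, A.~Ca\~nete, V.~Bayle, and F.~Morgan, \emph{On the isoperimetric problem in Euclidean space with density}, Calc. Var. Partial Differential Equations \textbf{31} (2008), 27--46.

\bibitem{sabina}
J.~C. Sabina~de Lis, \emph{Hopf maximum principle revisited}, Electron. J. Differential Equations (2015), no.~115.

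\bibitem{santilli}
M.~Santilli, \emph{Normal bundle and Almgren's geometric inequality for singular varieties of bounded mean curvature}, arXiv:1903.10379.

\bibitem{silini}
L.~Silini, \emph{Approaching the isoperimetric problem in $H^m_{\mathbb C}$ via the hyperbolic log-convex density conjecture}, arXiv:2208.00195.

\bibitem{white}
B.~White, \emph{Controlling area blow-up in minimal or bounded mean curvature varieties}, J. Differential Geom. \textbf{102} (2016), 501--535.

\end{thebibliography}

\end{document}
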